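\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\eqv}{\simeq}
\newcommand{\iso}{\cong}
\newcommand{\maps}{\colon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbT}{\mathbb{T}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\title[Contractible compacta without fixed points]{Contractible, locally contractible compacta need not have the fixed point property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
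  We construct a compact metric space which is contractible, has a basis of contractible open sets, and admits self-maps without fixed points arbitrarily close to the identity. This answers a question going back to Borsuk. We also prove that a finite group can act on a contractible, locally contractible compactum without a global fixed point if and only if its order is not a prime power. The method is to change the local structure of a space over a base while keeping its parametrized homotopy type. It also yields a locally contractible continuum which is not movable.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:introduction}

It is an old problem to decide how much of Brouwer's fixed point theorem is homotopy theory. A ball is compact, contractible, and locally contractible, and one would like to know whether these three properties are what force each of its self-maps to have a fixed point.

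For a compact metric space $X$, the following facts are known.
\begin{enumerate}
\item If $X$ is contractible, locally contractible, and finite-dimensional, then it is an absolute retract, and so has the fixed point property~\cite{borsuk:retracts}.
\item In infinite dimensions a contractible, locally contractible $X$ need not be an absolute retract, by an example of Borsuk~\cite{borsuk:lc}.
\item Contractibility alone does not give the fixed point property, by examples of Kinoshita~\cite{kinoshita} and Knill~\cite{knill}. These examples are not locally connected; see~\cite{bing} for others.
\item Cauty~\cite{cauty:algebraic} extended the Lefschetz theorem beyond absolute neighborhood retracts (ANRs) to locally equiconnected spaces. This is a uniform strengthening of local contractibility.
\end{enumerate}
What remains is the question, usually attributed to Borsuk, whether \emph{every} contractible and locally contractible compactum has the fixed point property. As far as we know it has remained open. We answer it negatively. In each of the following results, `locally contractible' can be taken in its strongest sense, that of having a basis of contractible open sets.
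\begin{enumerate}\renewcommand{\theenumi}{\alph{enumi}}
\item There is a contractible, locally contractible compactum with a homotopy $F_t$ such that $F_0$ is the identity and $F_t$ has no fixed point for any $t>0$ (Theorem~\ref{thm:main}).\label{item:main}
\item A finite group acts without a global fixed point on some contractible, locally contractible compactum if and only if its order is not a prime power (Theorem~\ref{thm:groups}). In particular, the fixed point property can fail for a homeomorphism of period~$6$.\label{item:groups}
\item There is a locally contractible continuum, all of whose homotopy groups vanish, which is not movable (Theorem~\ref{thm:movable}).\label{item:movable}
\end{enumerate}
Statement~(\ref{item:groups}) contrasts with Oliver's classification~\cite{oliver} for finite contractible complexes, where for instance a cyclic group always has a fixed point.

Our method is reminiscent of Shulman's comparison~\cite{shulman} of two ways to regard a space over a base. As a \emph{homotopy sheaf}, it is known through its behavior over small open sets. As a \emph{parametrized space}, it is known only up to maps which are equivalences of total spaces. Shulman identifies the second theory with the locally constant part of the first, so a single parametrized space has many representatives which are locally quite different. Now local contractibility and the absence of fixed points can be checked locally over a base, whereas contractibility depends only on the total space. Our slogan is therefore that \emph{one can choose the representative to arrange the local properties, and leave the homotopy type alone}.

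We apply it twice. First we replace the suspension of a space over a polyhedron by an equivalent space built from the fiberwise suspension. Iterating this infinitely often always produces a locally contractible compactum. One instance is a space $T$ with
\[T\eqv S^1\vee\Sigma^2T.\]
No Euler characteristic can be assigned to such a space, and this lets us assemble a contractible space by homotopy pushouts from seven pieces of the form $S^1\times Z$. Rotating the circles proves~(\ref{item:main}). Second, we replace each circle by an equivalent space over $S^1$ whose fibers carry group actions without fixed points. This proves~(\ref{item:groups}).

In \S\ref{sec:point-set} we collect some facts about double mapping cylinders. The infinite construction is carried out in \S\ref{sec:fiberwise}, and in \S\ref{sec:swindle} we use it to build the contractible space. We then prove~(\ref{item:main}) in \S\ref{sec:deformations}, (\ref{item:groups}) in \S\ref{sec:g-spaces}, and~(\ref{item:movable}) in \S\ref{sec:movability}. The last of these sections depends only on \S\S\ref{sec:point-set}--\ref{sec:fiberwise}.

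Several ingredients are borrowed. The space $T$ is a self-similar version of Borsuk's example~\cite{borsuk:lc}, and the reason for its local contractibility is his. The cancellation in \S\ref{sec:swindle} is an Eilenberg swindle, applied to the objects $Z\vee\Sigma Z$ familiar from~\cite{thomason}. Equivariant maps of degree zero were used by Conner and Floyd~\cite{conner-floyd} to obtain periodic maps of noncompact contractible spaces without fixed points; see~\cite{bartsch} for other groups. The shape realized in~(\ref{item:movable}) is that of Kahn's compactum~\cite{kahn}. The closest work to~(\ref{item:movable}) that we know of is that of Ferry~\cite{ferry} and of Daverman and Dranishnikov~\cite{daverman-dranishnikov} on compacta which are highly connected locally. We regard~(\ref{item:movable}) as a by-product, and~(\ref{item:main}) and~(\ref{item:groups}) as the main results.

\section{Point-set topology}
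\label{sec:point-set}

A \textbf{compactum} is a compact metrizable space, and all polyhedra are compact. A space is \textbf{locally contractible at $x$} if $x$ has a basis of contractible open neighborhoods, and \textbf{locally contractible} if this holds at every point. Borsuk's definition asks only that each neighborhood contain a smaller one which is null-homotopic in it, so our examples serve for his definition too. Polyhedra are locally contractible, and the property passes to open subsets, finite products, and disjoint unions.

Given maps of compacta $f\maps W\to A$ and $f'\maps W\to A'$, their \textbf{double mapping cylinder} is
\[D(f,f') = \big(A\sqcup (W\times[-1,1])\sqcup A'\big)\big/\big((w,1)\sim f(w),\ (w,-1)\sim f'(w)\big).\]
It is a Hausdorff quotient of a compactum, hence a compactum. As a set it is the disjoint union of $A$, $A'$, and the open subspace $W\times(-1,1)$. For an open set $V\subset A$ and $-1\le b<1$, we write $V_b$ for the image of $V\sqcup\big(f^{-1}(V)\times(b,1]\big)$ in $D(f,f')$.

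\begin{lemma}\label{lem:cyl-lc}
  The set $V_b$ is open in $D(f,f')$ and deformation retracts onto $V$. If $A$ is locally contractible at $a$, then so is $D(f,f')$, and likewise for $A'$. If $A$, $A'$, and $W$ are all locally contractible, then so is $D(f,f')$.
\end{lemma}
\begin{proof}
  The set $V\sqcup(f^{-1}(V)\times(b,1])$ is open and saturated, so $V_b$ is open. Sliding the cylinder coordinate up to $1$ retracts it onto $V$.

  Let $U$ be an open neighborhood of $a\in A$ in $D(f,f')$. Choose a contractible open neighborhood $V$ of $a$ in $A$ whose closure lies in $U$. The compact set $f^{-1}(\overline V)\times\{1\}$ lies in the preimage of $U$, so $V_b\subset U$ for $b$ close to $1$. This proves the second statement. The third follows, since $W\times(-1,1)$ is locally contractible when $W$ is.
\end{proof}

Note that the second statement requires nothing of $W$.

Three special cases will recur. The unreduced suspension $SW$ is the case $A=A'=*$. The join $E*E'$ is the double mapping cylinder of the two projections of $E\times E'$. The mapping torus of $h\maps F\to F$,
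\[\bbT(h) = F\times[0,1]\big/\big((x,1)\sim(h(x),0)\big),\]
is the double mapping cylinder of the maps $(\id,h)$ and $(\id,\id)$ from $F\sqcup F$ to $F$. Thus joins and mapping tori of locally contractible compacta are locally contractible.

Most of our spaces are not known to have the homotopy type of CW complexes, so we cannot use Whitehead's theorem. The symbol $\eqv$ always denotes an actual homotopy equivalence. We rely instead on the following standard \textbf{gluing theorem}, valid for arbitrary spaces~\cite[Ch.~4]{tomdieck}. If in a commutative diagram
\[\begin{array}{ccccc}
  A_1&\longleftarrow&W_1&\longrightarrow&A_1'\\
  \downarrow&&\downarrow&&\downarrow\\
  A_2&\longleftarrow&W_2&\longrightarrow&A_2'
\end{array}\]
the vertical maps are homotopy equivalences, then so is the induced map of double mapping cylinders. Moreover, changing $f$ and $f'$ by homotopies does not change the homotopy type of $D(f,f')$.

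\begin{lemma}\label{lem:torus}
  If $h\maps F\to F$ is homotopic to a constant map, then the projection $p\maps\bbT(h)\to S^1$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
  A homotopy of $h$ induces a homotopy equivalence of mapping tori, commuting with the projections up to homotopy. We may therefore assume that $h$ is constant at $x_0$. Then $s(t)=[x_0,t]$ is a section of $p$. Increasing the coordinate $t$ defines a semiflow on $\bbT(h)$ whose time-one map is $sp$, so $sp$ is homotopic to the identity.
\end{proof}

Finally, all our base points will be nondegenerate. We write $\Sigma$ for reduced suspension and use the following facts freely~\cite[Chs.~6 and~8]{may}. Collapsing a contractible subspace whose inclusion is a closed cofibration is a homotopy equivalence; in particular $SZ\eqv\Sigma Z$. A homotopy equivalence between path-connected, nondegenerately based spaces is homotopic to a based homotopy equivalence, so it can be wedged or smashed with any other based compactum.

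\section{Fiberwise suspensions}
\label{sec:fiberwise}

Let $M$ be a nonempty polyhedron, and let $\pi\maps Y\to M$ be a compactum over $M$. We view $M$ as the base of its cone $CM$, and $SM$ as the union of two such cones along $M$.

\begin{defn}
  The \textbf{capped suspension} $\Phi(Y)$ is the double mapping cylinder of two copies of the composite $Y\to M\subset CM$.
\end{defn}

In other words, $\Phi(Y)$ is the fiberwise suspension of $Y$ over $M$, with a cone attached along each of its two sections. It is functorial for maps over $M$. Writing $O=(-1,1)$, we have a natural decomposition of sets
\begin{equation}\label{eq:decomp}
  \Phi(Y) = CM\sqcup(O\times Y)\sqcup CM,
\end{equation}
in which $O\times Y$ is an open subspace. There are two natural maps
\[q\maps\Phi(Y)\to SM \qquad\text{and}\qquad \kappa\maps\Phi(Y)\to SY.\]
The map $q$ is the identity on each cone and sends $(s,y)$ to $\pi(y)\in M$. The map $\kappa$ collapses each cone to a point, and is a homotopy equivalence by the gluing theorem.

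When $Y=M$, both $q$ and $\kappa$ are reparametrizations of the suspension coordinate, so they are homotopic. By naturality, $q$ is homotopic to $S\pi\circ\kappa$ for every $Y$. Thus $\Phi(Y)$ and $SY$ represent the same parametrized space over $SM$. Locally, however, $\Phi(Y)$ is much better behaved, however wild $Y$ may be.

\begin{lemma}\label{lem:phi-local}
  Let $z\in\Phi(Y)$.
  \begin{enumerate}
  \item If $z\notin O\times Y$, then $\Phi(Y)$ is locally contractible at $z$.\label{item:cap}
  \item If $z\in O\times Y$, then for every neighborhood $U$ of $q(z)$ in $SM$, the set $q^{-1}(U)$ contains a contractible open neighborhood of $z$.\label{item:middle}
  \end{enumerate}
\end{lemma}
\begin{proof}
  The first statement follows from Lemma~\ref{lem:cyl-lc}, since $CM$ is a polyhedron. For the second, choose a contractible open neighborhood $V$ of $q(z)$ in the upper cone $CM$, with $V\subset U$. By Lemma~\ref{lem:cyl-lc} the set $V_{-1}$ is open and contractible. It contains $z$, and $q$ maps it into $V$.
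\end{proof}

We now iterate. Suppose given, for each $n\ge0$, a nonempty polyhedron $M_n$, a possibly empty polyhedron $P_n$, and a map
\[\varphi_n\maps SM_{n+1}\sqcup P_n\to M_n.\]
For a compactum $Y$ over $M_{n+1}$, put
\[\Phi_n(Y)=\Phi(Y)\sqcup P_n,\]
regarded as a space over $M_n$ by means of $\varphi_n\circ(q\sqcup\id)$. This defines a functor from compacta over $M_{n+1}$ to compacta over $M_n$. The structure map $\Phi_k(M_{k+1})\to M_k$ is a map over $M_k$, so for each $n$ we obtain a tower
\begin{equation}\label{eq:tower}
  M_n\longleftarrow\Phi_n(M_{n+1})\longleftarrow\Phi_n\Phi_{n+1}(M_{n+2})\longleftarrow\cdots.
\end{equation}
Let $Y_n$ be its inverse limit, a compactum with a map $\pi_n\maps Y_n\to M_n$. We write $K_n=\Phi_0\cdots\Phi_{n-1}(M_n)$ for the terms of the tower which defines $Y_0$.

\begin{lemma}\label{lem:limit}
  There is a homeomorphism $Y_n\iso\Phi_n(Y_{n+1})$ over $M_n$. Hence $Y_0\iso\Phi_0\cdots\Phi_{n-1}(Y_n)$, and the projection $p_n\maps Y_0\to K_n$ is obtained by applying $\Phi_0\cdots\Phi_{n-1}$ to $\pi_n$.
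\end{lemma}
\begin{proof}
  It suffices to show that $\Phi$ preserves limits of towers of compacta over $M$. The comparison map $\Phi(\lim Z_k)\to\lim\Phi(Z_k)$ is a bijection by~\eqref{eq:decomp}, and a continuous bijection of compacta is a homeomorphism.
\end{proof}

In particular, every $Y_n$ is nonempty.

\begin{thm}\label{thm:lc}
  Every $Y_n$ is locally contractible.
\end{thm}
\begin{proof}
  By renumbering, it suffices to treat $Y_0$. By~\eqref{eq:decomp} and Lemma~\ref{lem:limit}, we have a decreasing sequence of open subspaces
  \[Y_0\supset O\times Y_1\supset O^2\times Y_2\supset\cdots.\]
  Here $O^n\times Y_n$ is the preimage under $p_n$ of the open subspace $O^n\times M_n$ of $K_n$, and $p_n$ restricts on it to $\id\times\pi_n$. Let $x\in Y_0$.

  Suppose first that $x=(o,z)$ lies in $O^n\times Y_n$ but not in $O^{n+1}\times Y_{n+1}$. Then $z$ lies either in $P_n$ or in one of the two cones of $\Phi(Y_{n+1})$. By Lemma~\ref{lem:phi-local}(\ref{item:cap}), $Y_n$ is locally contractible at $z$, so $Y_0$ is locally contractible at $x$.

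  Otherwise $x$ lies in $O^n\times Y_n$ for all $n$. Let $U$ be a neighborhood of $x$. By the definition of the limit topology, $U$ contains the preimage of a neighborhood of $p_n(x)$ for some $n$. Writing $x=(o,z)\in O^n\times Y_n$, we conclude that
  \[U\supset O'\times\pi_n^{-1}(V)\]
  for some open box $O'\subset O^n$ around $o$ and some open neighborhood $V$ of $\pi_n(z)$. Now $z\in O\times Y_{n+1}$, and $\pi_n=\varphi_nq$ on $\Phi(Y_{n+1})$. By Lemma~\ref{lem:phi-local}(\ref{item:middle}), $\pi_n^{-1}(V)$ contains a contractible open neighborhood $U'$ of $z$. Then $O'\times U'$ is a contractible open neighborhood of $x$ inside $U$.
\end{proof}

\section{A contractible homotopy pushout}
\label{sec:swindle}

For the fixed point problem we need only the simplest instance of Theorem~\ref{thm:lc}.

\begin{prp}\label{prp:T}
  There are path-connected, nondegenerately based, locally contractible compacta $T$ and $T'$ with
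  \[T'\eqv\Sigma T\qquad\text{and}\qquad T\eqv S^1\vee\Sigma T'.\]
\end{prp}
\begin{proof}
  Let every $M_n$ be a point. Let $P_n$ be a point for $n$ odd and empty for $n$ even. In this case $\Phi(Y)$ is the suspension $SY$ with an arc attached at each pole. If $Y$ is nonempty, then $\Phi(Y)$ is path-connected, and we base it at the free end of one of these arcs.

  Put $T=Y_0$ and $T'=\Phi(T)$. The data are periodic, so $Y_2=T$, and Lemma~\ref{lem:limit} gives
  \[Y_1\iso T'\sqcup *\qquad\text{and}\qquad T\iso\Phi(T'\sqcup *).\]
  By Theorem~\ref{thm:lc}, both $T$ and $T'$ are locally contractible. We have $T'\eqv ST\eqv\Sigma T$. Finally, $T$ is obtained from the path-connected space $\Phi(T')$ by attaching a $1$-cell, so $T\eqv S^1\vee\Phi(T')\eqv S^1\vee\Sigma T'$.
\end{proof}

Thus $T$ has one sphere's worth of homology in each odd dimension, and $T'$ in each positive even dimension.

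Let $S^1=[0,1]/(0\sim1)$, based at $0$. For a based compactum $(Z,z_0)$, we define $R(Z)$ to be the double mapping cylinder of
\begin{equation}\label{eq:R}
  S^1\xleftarrow{\ \text{const}\ }S^1\xrightarrow{\ \theta\mapsto(\theta,z_0)\ }S^1\times Z,
\end{equation}
where the constant map has value $0$. We base $R(Z)$ at this point of the left-hand circle.

\begin{lemma}\label{lem:swindle}
  There is a homotopy equivalence $e\maps R(T)\to R(T')\vee S^1$.
\end{lemma}
\begin{proof}
  The image of the cylinder in $R(Z)$ is a disc, whose inclusion is a closed cofibration because $z_0$ is nondegenerate. Collapsing it gives
  \[R(Z)\eqv S^1\vee(S^1_+\wedge Z).\]
  The complex $S^1_+\wedge S^1$ is a $2$-sphere with two points identified, so it is homotopy equivalent to $S^1\vee S^2$. Smashing with $Z_0$, we see that whenever $Z\eqv\Sigma Z_0$ we have $S^1_+\wedge Z\eqv Z\vee\Sigma Z$, and so
  \[R(Z)\eqv S^1\vee Z\vee\Sigma Z.\]
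  This applies to both $T'\eqv\Sigma T$ and $T\eqv\Sigma(S^0\vee T')$. Therefore
  \[R(T)\eqv S^1\vee T\vee\Sigma T\eqv S^1\vee(S^1\vee\Sigma T')\vee T'\eqv R(T')\vee S^1.\qedhere\]
\end{proof}

Let $\pr_1$ and $\pr_2$ be the retractions of $R(T')\vee S^1$ onto its two summands, each collapsing the other summand. Put $a=\pr_1e$ and $a'=\pr_2e$. We define $X$ to be the double mapping cylinder of
\begin{equation}\label{eq:X}
  R(T')\xleftarrow{\ a\ }R(T)\xrightarrow{\ a'\ }S^1.
\end{equation}

\begin{prp}\label{prp:X}
  The compactum $X$ is contractible and locally contractible.
\end{prp}
\begin{proof}
  Local contractibility follows from Lemma~\ref{lem:cyl-lc}, applied to~\eqref{eq:R} and then to~\eqref{eq:X}.

  By the gluing theorem, $X\eqv D(\pr_1,\pr_2)$. The latter is the union of two closed subspaces, the images of $R(T')\times[-1,1]$ and of $S^1\times[-1,1]$. The first is a cone on $R(T')$ and the second is a disc. They meet in the arc $*\times[-1,1]$, which is a radius of the disc. The disc deformation retracts onto this radius, so $D(\pr_1,\pr_2)$ deformation retracts onto the cone.
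\end{proof}

\section{Fixed points and deformations}
\label{sec:deformations}

We have built $X$ from spaces of the form $S^1\times Z$, each of which can be rotated. The maps $a$ and $a'$ have no reason to respect the rotations, but the cylinders leave room to correct for this.

\begin{defn}
  A \textbf{displacement} of a compactum is a homotopy of self-maps $F_t$, for $0\le t\le1$, such that $F_0$ is the identity and $F_t$ has no fixed point when $t>0$.
\end{defn}

\begin{lemma}\label{lem:displace}
  If $A$, $A'$, and $W$ admit displacements, then so does $D(f,f')$, for any maps $f\maps W\to A$ and $f'\maps W\to A'$.
\end{lemma}
\begin{proof}
  Let $\alpha_t$, $\alpha'_t$, and $\omega_t$ be the three displacements. Let $F_t$ equal $\alpha_t$ on $A$ and $\alpha'_t$ on $A'$. For $(w,s)\in W\times[-1,1]$, put $u=(1+t)s$ and
  \[F_t(w,s)=
  \begin{cases}
    \alpha_{u-1}\big(f(w)\big) & \text{if } u\ge1\\
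    \big(\omega_{t(1-|u|)}(w),\,u\big) & \text{if } |u|\le1\\
    \alpha'_{|u|-1}\big(f'(w)\big) & \text{if } u\le-1.
  \end{cases}\]
  At $u=1$ the first two formulas both give $f(w)$. At $s=1$ we have $u-1=t$, so the first formula agrees with the definition on $A$. The same holds at the other end. Thus $F$ is well defined and continuous, and $F_0$ is the identity.

  Let $t>0$. There are no fixed points in $A$ or $A'$. There are none in $W\times\{0\}$, since $F_t(w,0)=(\omega_t(w),0)$. A point with $0<|s|<1$ is sent either into $A\sqcup A'$ or to the level $u\ne s$, so it is not fixed either.
\end{proof}

\begin{thm}\label{thm:main}
  The contractible, locally contractible compactum $X$ admits a displacement. In particular, it has self-maps without fixed points arbitrarily close to the identity.
\end{thm}
\begin{proof}
  Rotation through $t/2$ of a full turn is a displacement of $S^1$, and of $S^1\times Z$ for any $Z$. Lemma~\ref{lem:displace}, applied to~\eqref{eq:R}, gives displacements of $R(T)$ and $R(T')$. Applied to~\eqref{eq:X}, it gives one of $X$. By compactness, $F_t$ converges uniformly to the identity as $t\to0$.
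\end{proof}

\begin{rmk}
  It follows that $X$ is infinite-dimensional and is not an ANR. A metrizable space is an ANR if and only if all its open subsets have the homotopy type of CW complexes~\cite{cauty:anr}. Thus, in the terminology of~\cite{shulman}, $X$ is $m$-cofibrant and locally contractible, but not hereditarily $m$-cofibrant. It satisfies every condition for a `good ancestor' except this one.
\end{rmk}

\section{Fixed points and $G$-spaces}
\label{sec:g-spaces}

We now improve the self-map to a group action. Let $G$ be a finite group whose order is not a prime power. (We count $1$ as a prime power.) We say that a compactum with a $G$-action is \textbf{admissible} if it is locally contractible and no point of it is fixed by all of $G$. By Lemma~\ref{lem:cyl-lc}, admissible spaces are closed under double mapping cylinders of equivariant maps, and under products with locally contractible $G$-compacta. Hence they are closed under joins and under mapping tori of equivariant maps.

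The following is essentially due to Conner and Floyd~\cite{conner-floyd}; we include a proof for completeness.

\begin{lemma}\label{lem:degree-zero}
  There is an admissible sphere $\bbS$ with an equivariant map $\psi\maps\bbS\to\bbS$ which is nonequivariantly null-homotopic.
\end{lemma}
\begin{proof}
  Let $\bbS$ be the unit sphere in the space of complex functions on $G$ with sum zero. The group acts by left translation, preserving orientation, and has no global fixed point. For each proper subgroup $H$, the characteristic function of $H$ minus its mean has stabilizer exactly $H$, and so do its nonzero complex multiples. Thus $\bbS$ has infinitely many orbits containing a point with stabilizer $H$.

  The Sylow subgroups of $G$ are proper, and their indices have no common factor. We can therefore choose proper subgroups $H_1,\dots,H_r$, with repetitions allowed, and signs $\varepsilon_j$ such that
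  \[1+\sum_j\varepsilon_j[G:H_j]=0.\]
  Choose points $x_j$ in distinct orbits, with stabilizers $H_j$. Choose round discs $B_j$ centered at $x_j$, so small that the discs $gB_j$, for all $j$ and all $g\in G/H_j$, are disjoint. Let $B_j'\subset B_j$ be the concentric disc of half the radius.

  Let $\psi$ be the identity outside the discs $gB_j$. Let it map the shell between $\partial B_j'$ and $\partial B_j$ radially onto $B_j$, fixing $\partial B_j$ and sending $\partial B_j'$ to $x_j$. Both $B_j'/\partial B_j'$ and $\bbS$ are $H_j$-homeomorphic to the one-point compactification of the tangent space at $x_j$. So we can let $\psi$ map $B_j'$ to $\bbS$ by an $H_j$-homeomorphism $B_j'/\partial B_j'\to\bbS$ which takes the collapsed point to $x_j$. Reflection in the real hyperplane orthogonal to $\sqrt{-1}\,x_j$ commutes with $H_j$ and fixes $x_j$. Composing with it if necessary, we may assume that this homeomorphism has degree $\varepsilon_j$.

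  Extend $\psi$ to the other discs equivariantly. Its degree is $1+\sum_j\varepsilon_j[G:H_j]=0$, so it is null-homotopic by Hopf's theorem.
\end{proof}

The mapping torus $N=\bbT(\psi)$ is a space over $S^1$ whose fibers have no fixed points. Nevertheless, by Lemma~\ref{lem:torus}, as a parametrized space it is equivalent to the terminal object $S^1$. We would like to substitute it for the circles in $X$. To lift the maps $a$ and $a'$ we need such substitutes to have many sections, and fiberwise joins provide them.

\begin{lemma}\label{lem:replace}
  Let $R$ be either $S^1$ or $R(Z)$, for a based locally contractible compactum $Z$, and give it the trivial action. For every admissible $E$, there are an admissible space $R_E$ and equivariant maps
  \[E\times R\xrightarrow{\ i\ }R_E\xrightarrow{\ \rho\ }R\]
  such that $\rho i$ is the projection and $\rho$ is a nonequivariant homotopy equivalence.
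\end{lemma}
\begin{proof}
  For $R=S^1$, we take $R_E$ to be
  \[N(E)=\bbT\big(\id_E*\psi\maps E*\bbS\to E*\bbS\big).\]
  This is the fiberwise join of $E\times S^1$ and $N$ over $S^1$. The map $\id_E*\psi$ is homotopic to one which factors through the cone on $E$, so it is null-homotopic. By Lemma~\ref{lem:torus}, the projection $\rho\maps N(E)\to S^1$ is a homotopy equivalence. Since $\id_E*\psi$ is the identity on $E$, we have an inclusion $i\maps E\times S^1\to N(E)$ over $S^1$.

  Now let $R=R(Z)$. Writing points of a join as triples, there is an equivariant map
  \[N(E)\to E*N,\qquad[(x,s,y),t]\mapsto(x,s,[y,t]),\]
  for $x\in E$ and $y\in\bbS$. It restricts on $E\times S^1$ to the projection onto $E$. The space $E*N$ is admissible, and it is contained in the fiber of $N(E*N)$ over $0\in S^1$. Composing, we obtain an equivariant map $c\maps N(E)\to N(E*N)$ with image in that fiber. We then have a commutative diagram of equivariant maps
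  \[\begin{array}{ccccc}
    E\times S^1&\xleftarrow{\ \id\times\text{const}\ }&E\times S^1&\longrightarrow&E\times S^1\times Z\\
    \downarrow&&\downarrow&&\downarrow\\
    N(E*N)&\xleftarrow{\qquad c\qquad}&N(E)&\longrightarrow&N(E)\times Z\\
    \downarrow&&\downarrow&&\downarrow\\
    S^1&\xleftarrow{\quad\text{const}\quad}&S^1&\longrightarrow&S^1\times Z.
  \end{array}\]
  The right-pointing maps are inclusions at the base point of $Z$. The vertical maps are given by the case $R=S^1$, using $E\subset E*N$ in the left column. Each vertical composite is a projection, and each lower vertical map is a homotopy equivalence.

  Let $R_E$ be the double mapping cylinder of the middle row. Those of the top and bottom rows are $E\times R(Z)$ and $R(Z)$, and the gluing theorem completes the proof.
\end{proof}

\begin{thm}\label{thm:groups}
  A finite group acts without a global fixed point on some contractible, locally contractible compactum if and only if its order is not a prime power.
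\end{thm}
\begin{proof}
  By Smith theory, a finite $p$-group acting on a compact Hausdorff space with the mod $p$ \v{C}ech cohomology of a point has a fixed point~\cite[III.7]{bredon}. This gives one direction.

  For the other, let $G$ be as above. Apply Lemma~\ref{lem:replace} to $R(T)$, with $E=\bbS$. We obtain an admissible space $W$ and an invariant map $\rho\maps W\to R(T)$ which is a homotopy equivalence. Now apply the lemma to $R(T')$ and to $S^1$, this time with $E=W$. We obtain admissible spaces $A$ and $A'$ and equivariant maps
  \[W\times R(T')\xrightarrow{\ i\ }A\longrightarrow R(T')\qquad\text{and}\qquad W\times S^1\xrightarrow{\ i'\ }A'\longrightarrow S^1.\]
  Define $b\maps W\to A$ and $b'\maps W\to A'$ by
  \[b(w)=i\big(w,a\rho(w)\big)\qquad\text{and}\qquad b'(w)=i'\big(w,a'\rho(w)\big).\]
  These maps are equivariant, so $D(b,b')$ is admissible. Moreover, the diagram
  \[\begin{array}{ccccc}
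    A&\xleftarrow{\ b\ }&W&\xrightarrow{\ b'\ }&A'\\
    \downarrow&&\downarrow&&\downarrow\\
    R(T')&\xleftarrow{\ a\ }&R(T)&\xrightarrow{\ a'\ }&S^1
  \end{array}\]
  commutes, and its vertical maps are homotopy equivalences. Hence $D(b,b')\eqv X$, which is contractible by Proposition~\ref{prp:X}.
\end{proof}

\begin{cor}
  There is a contractible, locally contractible compactum with a homeomorphism of period $6$ which has no fixed point.
\end{cor}
\begin{proof}
  Take $G$ cyclic of order $6$. A point fixed by a generator would be fixed by $G$. The generator has order exactly $6$ on the space, since by Theorem~\ref{thm:groups} the action cannot factor through a group of prime power order.
\end{proof}

\section{Movability}
\label{sec:movability}

So far we have used Theorem~\ref{thm:lc} only when the bases $M_n$ are points. With more interesting bases, it realizes shapes which are far from those of polyhedra.

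We recall the relevant notion, introduced by Borsuk~\cite{borsuk:movable}, in the form given in~\cite{mardesic-segal}. Let a compactum be the limit of a tower of compact ANRs $K_n$ with bonding maps $p_{nm}\maps K_m\to K_n$. It is \textbf{movable} if for each $n$ there is an $m\ge n$ such that, for every $k\ge m$, the map $p_{nm}$ factors up to homotopy through $p_{nk}$. This does not depend on the tower, and is an invariant of shape. In particular, contractible compacta are movable.

\begin{prp}\label{prp:shape}
  In the situation of \S\ref{sec:fiberwise}, suppose that every $P_n$ is empty. Then all homotopy groups of $Y_0$ vanish, and $(K_n)$ is a tower of compact ANRs which is isomorphic, in the homotopy category, to
  \begin{equation}\label{eq:susp-tower}
    M_0\xleftarrow{\ \varphi_0\ }SM_1\xleftarrow{\ S\varphi_1\ }S^2M_2\xleftarrow{\ S^2\varphi_2\ }\cdots.
  \end{equation}
\end{prp}
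\begin{proof}
  A double mapping cylinder of compact ANRs is a compact ANR~\cite[Ch.~V]{borsuk:retracts}, so each $K_n$ is one. Iterating $\kappa$ gives a homotopy equivalence
  \[\kappa_n\maps\Phi_0\cdots\Phi_{n-1}(Y)\to S^nY\]
  which is natural in the compactum $Y$ over $M_n$.

  Taking $Y=Y_n$, we find that $Y_0\eqv S^nY_n$. The $n$-fold suspension of any nonempty space is $(n-1)$-connected, by the van Kampen, Mayer--Vietoris, and Hurewicz theorems. Since $n$ is arbitrary, $Y_0$ is path-connected and its homotopy groups vanish.

  Taking $Y=M_n$, we find that $K_n\eqv S^nM_n$. By naturality, $\kappa_n$ carries the bonding map $K_{n+1}\to K_n$ to
  \[S^n(\varphi_nq)\maps S^n\Phi(M_{n+1})\to S^nM_n.\]
  Since $q$ is homotopic to $\kappa$ on $\Phi(M_{n+1})$, these equivalences commute up to homotopy with the bonding maps of~\eqref{eq:susp-tower}.
\end{proof}

\begin{thm}\label{thm:movable}
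  There is a locally contractible continuum, all of whose homotopy groups vanish, which is not movable, and hence not contractible.
\end{thm}
\begin{proof}
  By a theorem of Adams~\cite[Thm.~1.7]{adams}, there are a mod $3$ Moore space $L$ and a map $v\maps S^4L\to L$ such that all the composites
  \[v\circ S^4v\circ\cdots\circ S^{4k}v\]
  are essential; they induce isomorphisms on nonzero reduced $K$-theory groups. We may take $L$ to be a polyhedron. Put $M_{4k}=L$, and $M_{4k+j}=S^{4-j}L$ for $j=1,2,3$. Let every $P_n$ be empty, let $\varphi_{4k}=v$, and let the other maps $\varphi_n$ be identities.

  By Theorem~\ref{thm:lc} and Proposition~\ref{prp:shape}, $Y_0$ is a locally contractible continuum with trivial homotopy groups, and every map $p_{0m}\maps K_m\to K_0$ is essential. Fix $m$, and let $k$ exceed the dimension of $S^mM_m$. Since $K_k\eqv S^kM_k$ is $(k-1)$-connected, every map $K_m\to K_k$ is null-homotopic. Thus $p_{0m}$ does not factor through $p_{0k}$ up to homotopy, and $Y_0$ is not movable.
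\end{proof}

\end{document}
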